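# Plancherel formula and discrete series for DAHA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the regular trace of the double affine Hecke algebra (DAHA) of any reduced irreducible root system. It is an integral against an elliptic density, it is characterized by a decay property, and it is invariant under the projective $PSL_2(\mathbb Z)$, in particular under the Fourier transform. For $t=q^k$ with $|k|<1/h$, and in the corresponding range of unequal parameters, we decompose it over irreducible modules. For these and for all generic positive parameters we classify the square integrable modules. They sit at the double affine residual points, and their formal degrees are quotients of theta functions. The Fourier invariance gives a finite system of linear relations among these formal degrees.

*Key words:* double affine Hecke algebras; traces; Plancherel measure; residual points; formal degrees; theta functions.

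*MSC (2020):* 20C08, 22E35, 33D52, 33D80.

## 1. Introduction

Harmonic analysis on an affine Hecke algebra (AHA) is the spectral theory of its regular trace. Cherednik and Hicks [CH], continuing [C2], approach the spherical part of this theory through the coinvariant $\mathrm{ct}(f\mu)$ of the polynomial representation $\mathscr X$ of DAHA. They leave harmonic analysis on DAHA itself as an open problem. They expect a regular representation with a $q,t$-discrete series, attached to the double affine residual points and containing $\mathscr X$. They also view DAHA as a source of hidden symmetries of the AHA Plancherel measure. This paper develops such a theory.

An element of DAHA is a difference-reflection operator $H=\sum_u H_u\,u$, where $u$ runs over the extended affine Weyl group. We put
$$
\mathrm{Tr}(H)=\mathrm{ct}(H_{\rm id}\,\Omega),\qquad 
\Omega=\prod_{\tilde\alpha>0}\frac{(1-X_{\tilde\alpha})^2}{(1-t_\alpha X_{\tilde\alpha})(1-t_\alpha^{-1}X_{\tilde\alpha})}. \tag{1.1}
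$$
The density $\Omega$ is an elliptic function. It is $\mu/\tilde\mu$ in the notation of [CH].

**Fourier invariance.** Formula (1.1) treats the generators $X$ and $Y$ very differently. Nevertheless, $\mathrm{Tr}$ is a trace fixed by the whole projective $PSL_2(\mathbb Z)$ (Theorem 3.1). We characterize it by its decay in the $X$-direction, and then prove its decay in the $Y$-direction by an estimate for folded galleries. The trace continues meromorphically to all $t$ (Theorem 4.1).

**Plancherel formula and discrete series.** Theorem 5.3 decomposes $\mathrm{Tr}$ over irreducible DAHA modules, with an explicit measure. Theorem 6.2 classifies the square integrable modules, matches their weights with the residual points of $\Omega$, and gives their formal degrees. For $t>1$ the Fourier transform of $\mathscr X$ is one of them, and the coinvariant of [CH] is one atom of the Plancherel formula.

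**The hidden symmetry.** In Theorem 7.1 the formal degrees are assembled into a function of an elliptic element $w\in W$ and two $w$-fixed points $x,y$ of a torus. This function is invariant under $SL_2(\mathbb Z)$ acting on $(x,y)$. The resulting relations connect the discrete series of different AHA. For $B_2$ they give a four-term theta identity, which recovers the constants in the rank-two formal degrees from rank one.

**Earlier work.** The AHA prototype of (1.1) is Opdam's formula [O1]. We rely on the AHA Plancherel theory of Heckman, Opdam and Solleveld [HO, O2, OS1, OS2]. The irreducibility argument in Section 5 is the usual one with intertwiners [L, C1]; see [V] for the classification of simple DAHA modules. The expansion used in Lemma 3.2 is that of alcove walks [Ra], and its coefficients also enter the affine symmetrizer of [CM]. Computing formal degrees from projective resolutions follows [Re, OS1].

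In the simply-laced case, $\Omega$ is essentially the integrand of the Schur index of $\mathcal N=4$ gauge theory. Integrals of the shape (1.1) on spherical algebras occur in [GKL, GT]. Their trace property for Coulomb branches is treated in [K], by the method of [GKV]. Their invariance under duality is a prediction of physics; the equality of the indices of $B_n$ and $C_n$, without insertions, is proved in [HRW]. We know of no earlier Plancherel formula, discrete series or formal degrees for DAHA.

**Scope.** The continuous decomposition is proved in the range (5.1). This range contains any given $t>0$ once $q$ is small. The other main results hold for all generic $q$ as well. As in [CH], the forms on DAHA modules are bilinear, and we do not address the unitary dual.

## 2. Affine root systems, DAHA and AHA

Let $R\subset\mathbb R^n$ be a reduced irreducible root system, with Weyl group $W$, lattices $Q\subset P$ and dominant weights $P_+$. We use the twisted conventions of [CH], so $\nu_\alpha=(\alpha,\alpha)/2$ equals $1$ for short roots. The symbol $[b,j]$ denotes the affine function $(b,x)+j$, with *gradient* $b$.

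The affine roots are $\tilde\alpha=[\alpha,\nu_\alpha j]$ for $\alpha\in R$, $j\in\mathbb Z$. The simple ones are $\alpha_1,\dots,\alpha_n$ and $\alpha_0=[-\vartheta,1]$, where $\vartheta$ is the highest short root. They bound the open alcove $\mathcal C$. The group $\widehat W=P\rtimes W$ acts on $\mathbb R^n$ and on functions. It is generated by the $s_i$ and the stabilizer $\Pi$ of $\mathcal C$.

**The algebra.** The parameters $t_\alpha=t_\nu$ depend only on $\nu=\nu_\alpha$, and $t_i=t_{\alpha_i}$. Set $\Lambda=\mathbb C[t_\nu^{\pm1/2}]$ and $\mathbb K=\Lambda[q^{\pm1/m}]$, where $m$ is divisible enough for all fractional powers below. Let $X_{[b,j]}=q^jX_b=q^{(b,x)+j}$ and $\mathscr X=\mathbb K[X_b,\,b\in P]$. Let $\mathcal R$ be the localization of $\mathscr X$ at all $1-X_{\tilde\alpha}$.

The DAHA $\mathbb H$ is the subalgebra of $\mathcal R\rtimes\widehat W$ generated by $\mathscr X$, $\Pi$ and $T_0,\dots,T_n$, where
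$$
T_i=c_{\alpha_i}s_i+\frac{\Delta_i}{1-X_{\alpha_i}},\qquad 
T_i^{-1}=c_{\alpha_i}s_i+\frac{\Delta_iX_{\alpha_i}}{1-X_{\alpha_i}},\qquad 
c_{\tilde\alpha}=t_\alpha^{-1/2}\,\frac{1-t_\alpha X_{\tilde\alpha}}{1-X_{\tilde\alpha}}, \tag{2.1}
$$
and $\Delta_i=t_i^{1/2}-t_i^{-1/2}$. It contains the intertwiners
$$
\Phi_i=(1-X_{\alpha_i})T_i-\Delta_i=t_i^{-1/2}(1-t_iX_{\alpha_i})\,s_i .
$$

We use the following facts from [C1, Ch. 3]. They also hold for numerical $t_\nu$ and $0<q<1$.

- Both $\{X_bT_u\}$ and $\{T_uX_b\}$, for $b\in P$ and $u\in\widehat W$, are bases of $\mathbb H$.
- The elements $Y_b=T_b$, $b\in P_+$, extend to a homomorphism $b\mapsto Y_b$ on $P$. There is an anti-involution $\varphi$ with $\varphi(X_b)=Y_b^{-1}$ that fixes $\mathbb K$ and $T_1,\dots,T_n$.
- Conjugation by $q^{(x,x)/2}$ is an automorphism $\tau_+$. Together with $\tau_-=\varphi\tau_+\varphi$, it generates the action of the projective $PSL_2(\mathbb Z)$.
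- The Fourier automorphism $\sigma=\tau_+\tau_-^{-1}\tau_+$ sends $X_b$ to $Y_b^{-1}$ and fixes $T_1,\dots,T_n$.

The anti-involution of [CH] is $\Diamond=\varphi\sigma^{-1}$. Let $\mathfrak m\subset\Lambda$ be the ideal generated by the $t_\nu^{1/2}-1$. Then $\mathbb H_1=\mathbb H/\mathfrak m\mathbb H$ is the crossed product of the Laurent polynomials with $\widehat W$.

**Parabolic subalgebras.** For $v\in\overline{\mathcal C}$, let $R_v$ be the finite root system of affine roots vanishing at $v$, and $W_v$ its Weyl group. The stabilizer of $v$ is $\widehat W_v=W_v\rtimes\Pi_v$. Let $\mathcal H_v$ be the span of the $X_bT_u$ with $u\in\widehat W_v$, and $\mathcal H_v^\circ$ the span of those with $u\in W_v$. Put
$$
E_v(H)=\sum_{u\in\widehat W_v}H_u\,u .
$$

**Lemma 2.1.** *For $H\in\mathbb H$, one has $E_v(H)=g^{-1}A$, where $A\in\mathcal H_v$ and $g$ is a $\widehat W_v$-invariant product of binomials $1-X_{\tilde\alpha}$ with $\tilde\alpha(v)>0$.*

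*Proof.* Let $\mathcal A$ be the localization of $\mathcal H_v^\circ$ at these central elements $g$. It contains $(1-X_{\tilde\alpha})^{-1}$ for all $\tilde\alpha\notin R_v$. Let $D$ consist of the $u\in\widehat W$ such that $u^{-1}$ keeps the positive roots of $R_v$ positive.

The space $\bigoplus_{u\in D}\mathcal Au$ contains $1$ and is stable under right multiplication by $X_b$ and $\Pi$. For $u\in D$ and $\beta=u(\alpha_i)$,
$$
uT_i=c_\beta\,us_i+\Delta_i(1-X_\beta)^{-1}u .
$$
If $\beta\notin R_v$, then $us_i\in D$ and both coefficients lie in $\mathcal A$. If $\beta\in R_v$, then $\beta$ is a simple root $\alpha_j$ of $R_v$, because $u\in D$ and $u^{-1}(\beta)$ is simple. In that case $uT_i=T_ju$.

So this space contains $\mathbb H$. It remains to note that $D\cap\widehat W_v=\Pi_v$. ∎

**The density.** Put $\theta_\alpha(X)=\prod_{j\ge0}(1-q^{\nu_\alpha j}X)(1-q^{\nu_\alpha(j+1)}X^{-1})$. Then
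$$
\Omega=\prod_{\tilde\alpha>0}\frac1{c_{\tilde\alpha}c_{-\tilde\alpha}}=\prod_{\alpha\in R_+}F_\alpha(X_\alpha),\qquad 
F_\alpha(X)=\frac{\theta_\alpha(X)^2}{\theta_\alpha(t_\alpha X)\,\theta_\alpha(t_\alpha^{-1}X)}. \tag{2.2}
$$
Write $\Omega=\Omega_v\,z_v$, where $\Omega_v$ collects the factors with $\tilde\alpha\in R_v$. The factor $z_v$ is the product over $\tilde\alpha(v)>0$, so it is $\widehat W_v$-invariant.

For numerical parameters, *weights* are the joint eigenvalues of the $X_b$. They are points $\xi\in\mathrm{Hom}(P,\mathbb C^*)$. Define $\Re\xi\in\mathbb R^n$ by $|X_b(\xi)|=|q|^{(b,\Re\xi)}$. On a compact torus $\Re\xi=p$, we write $d\xi$ for the invariant probability measure.

A point $\xi$ is *residual* for $\Omega$ if the number of binomials in the denominator of (1.1) vanishing at $\xi$ exceeds that in the numerator by at least $n$, counting multiplicities. This condition is $\widehat W$-invariant. We write $\Omega^\bullet(\xi)$ for the value of $\Omega$ with the vanishing binomials deleted. The same terms apply to $\Omega_v$.

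**AHA harmonic analysis.** Now let $v$ be a vertex of $\mathcal C$, and set $X_b^v=q^{-(b,v)}X_b$. In these generators $\mathcal H_v$ does not depend on $q$. It is the AHA of $\Gamma_v=P\rtimes\widehat W_v$ with parameters $t_\nu^{-1}$. Its standard basis $\{N_g\}$ satisfies $N_{s_j}=T_j^{-1}$, and $N_b=X_b^v$ for $R_v$-dominant $b$. The regular trace is given by $\langle N_gN_{g'}\rangle_v=\delta_{gg',1}$.

Let $t_\nu>0$. Then $\{N_g\}$ is an orthonormal basis of the completion $L^2(\mathcal H_v)$, and
$$
\langle A\rangle_v=\int\mathrm{tr}\,\pi(A)\,d\eta_v(\pi). \tag{2.3}
$$
Here $\eta_v$ is a finite positive measure on the irreducible tempered modules, which are unitary and finite-dimensional. Its finitely many atoms $\delta$ form the discrete series, and their masses are the formal degrees $d(\delta)$.

The weights of an irreducible $\pi$ lie in one $\widehat W_v$-orbit, its central character. So an invariant function $f$ has a value $f(\pi)$. We need three published results. Put $EP=\sum_j(-1)^j\dim\mathrm{Ext}^j$.

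**(F1)** [O2, §3], [OS2, Theorem 4.6]. The central characters of the discrete series are exactly the orbits of the residual points $\xi$ of $\Omega_v$. Moreover, $d(\delta)=C_\delta\,\Omega_v^\bullet(\xi)$ with $C_\delta\in\mathbb Q^\times$.

**(F2)** [OS1]. Finite-dimensional modules have finite resolutions by finitely generated projectives. For $\delta$ discrete and $\pi$ irreducible tempered, $\mathrm{Ext}^j(\delta,\pi)=0$ when $j>0$.

**(F3)** [OS1]. A finite-dimensional $\mathcal H_v^\circ$-module $\pi$ deforms continuously along the parameters $t_\nu^\epsilon$ to a representation of $\Gamma_v^\circ=P\rtimes W_v$ at $\epsilon=0$. Let $\chi_\pi$ be the character of the latter. Then
$$
EP(\pi,\pi')=\sum_g m_g\,\overline{\chi_\pi(g)}\,\chi_{\pi'}(g),\qquad m_g>0,
$$
summed over the finitely many *elliptic* classes of $\Gamma_v^\circ$, those with a unique fixed point.

The first two results are published for $\mathcal H_v^\circ$. They pass to $\mathcal H_v=\mathcal H_v^\circ\rtimes\Pi_v$ by Clifford theory: formal degrees change by rational factors, and Ext groups are replaced by their $\Pi_v$-invariants.

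## 3. The trace and the Fourier transform

In this section the parameters are formal. Consider the series in the $X_{[b,j]}$, with coefficients in $\Lambda$, that are supported in finitely many translates of $\sum_{i\ge 0}\mathbb Z_+\alpha_i$. They form a ring containing $\mathcal R$ and $\Omega^{\pm1}$. The *constant term* $\mathrm{ct}$ is the sum of the terms with $b=0$. Thus (1.1) defines a $\mathbb K$-linear map
$$
\mathrm{Tr}:\mathbb H\to\widehat{\mathbb K}=\Lambda((q^{1/m})),\qquad \mathrm{Tr}(1)\in1+q\Lambda[[q]].
$$

Fix $p\in\mathcal C$, and let $\mathrm{ord}\,f$ be the minimum of $[b,j](p)$ over the support of $f$. The $q$-adic order of $\mathrm{ct}(f)$ is at least $\mathrm{ord}\,f$.

**Theorem 3.1.** *(i) One has $\mathrm{Tr}(AB)=\mathrm{Tr}(BA)$, and this bilinear form on $\mathbb H$ is nondegenerate.*

*(ii) Up to a factor from $\widehat{\mathbb K}$, $\mathrm{Tr}$ is the only $\mathbb K$-linear trace $\lambda:\mathbb H\to\widehat{\mathbb K}$ such that, $q$-adically,*
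$$
\lim_{N\to+\infty}\lambda(X_{Nb}H)=0\qquad\text{for all }H\in\mathbb H,\ \ 0\ne b\in P_+. \tag{3.1}
$$

*(iii) The trace $\mathrm{Tr}$ is invariant under $\varphi$, under $\Diamond$ and under the projective $PSL_2(\mathbb Z)$.*

*Proof.* (i) It suffices to take a generator for $A$. The case $A=X_b$ is clear. So is $A\in\Pi$, since $\Pi$ permutes the positive roots.

For $A=T_i$, apply Lemma 2.1 with $R_v=\{\pm\alpha_i\}$. It gives $B_{s_i}=f\,c_{\alpha_i}$, where the denominator of $f$ involves only positive roots other than $\alpha_i$. By (2.1) and (2.2),
$$
(T_iB-BT_i)_{\rm id}\,\Omega=\bigl(s_i(f)-f\bigr)\,c_{\alpha_i}c_{-\alpha_i}\,\Omega=\bigl(s_i(f)-f\bigr)\,z_v .
$$
The reflection $s_i$ permutes the positive roots other than $\alpha_i$. Hence the expansion of $s_i(f)z_v$ is obtained from that of $fz_v$ by applying $s_i$ to each monomial. The two constant terms agree.

Suppose that $\mathrm{Tr}(HB)=0$ for all $B$. Given $u\in\widehat W$, a suitable product of the $\Phi_i$ and an element of $\Pi$ equals $u^{-1}f$ with $0\neq f\in\mathscr X$. Taking $B=u^{-1}fX_b$ for all $b$ gives $H_uf\,\Omega=0$. So $H=0$.

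(ii) The trace $\mathrm{Tr}$ satisfies (3.1) because $(b,p)>0$. Since $\mathrm{Tr}(1)$ is a unit, we must show that (3.1) and $\lambda(1)=0$ force $\lambda=0$.

Assume that all $q$-coefficients of all values of $\lambda$ lie in $\mathfrak m^r$. Reduction modulo $\mathfrak m^{r+1}$ gives a trace $\bar\lambda$ on $\mathbb H_1$, with values in $(\mathfrak m^r/\mathfrak m^{r+1})((q^{1/m}))$. Conjugation by $W$ shows that $\bar\lambda$ satisfies (3.1) for every nonzero $b\in P$.

Let $g=X_au$ with $u\ne{\rm id}$. Choose $b\in P$ such that $[b,0]-u[b,0]=[b',j]$ is nonzero. Changing the sign of $b$ if necessary, assume $j\ge0$. Conjugation by $X_{Nb}$ gives
$$
\bar\lambda(g)=q^{Nj}\,\bar\lambda(X_{Nb'}\,g).
$$
The right side tends to $0$, by (3.1) if $b'\ne0$ and because $j>0$ otherwise. Thus $\bar\lambda(g)=0$.

Conjugation by translations gives $\bar\lambda(X_a)=q^{-(a,b)}\bar\lambda(X_a)$ for all $b\in P$. So $\bar\lambda(X_a)=0$ for $a\neq0$, and hence $\bar\lambda=0$. By induction on $r$, all coefficients lie in $\bigcap_r\mathfrak m^r=0$.

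(iii) We need decay in the $Y$-direction.

**Lemma 3.2.** *For all $\hat w,u\in\widehat W$,*
$$
\sqrt2\;\mathrm{ord}\,\bigl(T_{\hat w^{-1}}^{-1}\bigr)_u\ \ge\ |\hat w(p)-p|-|u(p)-p| .
$$

*Proof.* Take a reduced decomposition $\hat w=s_{i_1}\cdots s_{i_l}\varpi$ with $\varpi\in\Pi$. Expand $T_{\hat w^{-1}}^{-1}=T_{i_1}^{-1}\cdots T_{i_l}^{-1}\varpi$ using (2.1). The terms are indexed by $\epsilon\in\{0,1\}^l$. For a term contributing to the coefficient of $u$, put
$$
u_r=s_{i_1}^{\epsilon_1}\cdots s_{i_r}^{\epsilon_r},\qquad\beta_r=u_{r-1}(\alpha_{i_r}),\qquad y_r=u_r\,s_{i_{r+1}}\cdots s_{i_l}\varpi(p).
$$
Then $y_0=\hat w(p)$ and $y_l=u(p)$.

If $\epsilon_r=1$, the $r$-th factor of the term is $c_{\beta_r}$. It has order $0$, and $y_r=y_{r-1}$.

If $\epsilon_r=0$, the factor is $\Delta_{i_r}X_{\beta_r}/(1-X_{\beta_r})$, of order $\max(\beta_r(p),0)$. Here $y_r=s_{\beta_r}(y_{r-1})$, and $\beta_r(y_{r-1})<0$ because the decomposition is reduced. There are two cases.

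- If $\beta_r(p)<0$, then $p$ and $y_{r-1}$ are on the same side of the mirror. So $|y_r-p|\ge|y_{r-1}-p|$.
- If $\beta_r(p)>0$, then $|y_{r-1}-p|-|y_r-p|\le|p-s_{\beta_r}(p)|\le\sqrt2\,\beta_r(p)$.

At each step, the distance to $p$ drops by at most $\sqrt2$ times the order of the factor. Summing over $r$ proves the lemma. ∎

For $0\ne b\in P_+$ and $B=\varphi(H)$, we have
$$
\mathrm{Tr}\,\varphi(X_{Nb}H)=\mathrm{Tr}(T_{Nb}^{-1}B)=\sum_u\mathrm{ct}\Bigl((T_{Nb}^{-1})_u\;u(B_{u^{-1}})\,\Omega\Bigr).
$$
The sum runs over a finite set independent of $N$, so it tends to $0$ by the lemma. Thus $\mathrm{Tr}\circ\varphi$ is a trace satisfying (3.1). It agrees with $\mathrm{Tr}$ at $1$, so it equals $\mathrm{Tr}$ by (ii).

Finally, $\tau_+$ does not change $H_{\rm id}$, and $\tau_-$ and $\Diamond$ are words in $\tau_+^{\pm1}$ and $\varphi$. This completes the proof of Theorem 3.1. ∎

**Comments.** The form $\mathrm{Tr}(A^\Diamond B)$ is symmetric and nondegenerate, and it induces $\Diamond$ on the left regular representation. It is the inner product of that representation in the sense of [CH]. At $t=1$, $\mathrm{Tr}$ is the standard trace of the quantum torus crossed with $W$.

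## 4. Meromorphic continuation

We call $q$ *generic* if no power $q^a$ with $a\ge1$ lies in the group generated by the $t_\nu$.

**Theorem 4.1.** *Each series $\mathrm{Tr}(H)$ converges for small $q\neq 0$ and continues meromorphically to all $0<|q|<1$, $t_\nu\in\mathbb C^*$. The continuation is regular wherever $q$ is generic.*

*Proof.* Fix $C>0$ and consider the domain $|q|^C<|t_\nu|<|q|^{-C}$. For $w\in W$ put $p_w=p+Cw(\rho^\vee)$, where $\rho^\vee$ is the half-sum of the positive coroots.

Let $S$ be a finite set of positive affine roots containing those in the denominator of $H_{\rm id}$ and those with $\tilde\alpha(p_w)\le C$ for some $w$. Write $H_{\rm id}\Omega=G/F$. Here $F$ is a finite product of binomials $1-t_\alpha^{\epsilon}X_{\tilde\alpha}$ with $\tilde\alpha\in S$ and $\epsilon\in\{0,\pm1\}$. The numerator $G$ is a Laurent polynomial times the factors of $\Omega$ with $\tilde\alpha\notin S$. Let $F_w$ be the product of the factors of $F$ whose gradient is not in $w(R_+)$.

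Consider a common zero of all the $F_w$, treating $q,t,X$ as variables. The gradients of the factors vanishing there are contained in no $w(R_+)$, and hence in no open half-space. So a nontrivial $\mathbb Z_+$-combination of them is zero. The same combination of the positive affine roots is an integer $a\ge1$. Therefore $q^a$ equals a monomial in the $t_\nu^{\pm1}$ at this point.

Choose one such relation for each of the finitely many possible sets of factors. The Nullstellensatz gives
$$
D=\sum_{w\in W} g_wF_w,\qquad g_w\in\mathscr X,
$$
where $D$ is a product of binomials $1-q^a\prod_\nu t_\nu^{j_\nu}$ with $a\ge1$.

All roots left in the denominator of $F_wG/F$ satisfy $\tilde\alpha(p_w)>C$. So its expansion converges absolutely on the torus $\Re\xi=p_w$, locally uniformly in our domain. Hence
$$
D\cdot\mathrm{Tr}(H)=\sum_{w\in W}\int_{\Re\xi=p_w}g_wF_w\,H_{\rm id}\,\Omega\;d\xi
$$
is holomorphic there. These connected domains exhaust the parameter space as $C\to\infty$. ∎

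The trace property and the invariance in Theorem 3.1 persist under this continuation.

## 5. Induced modules and the Plancherel formula

From now on $0<q<1$ and $t_\alpha=q^{\nu_\alpha k_\alpha}$ with real $k_\alpha$. Put $\kappa_\alpha=\nu_\alpha|k_\alpha|$ and $\rho_k=\frac12\sum_{\alpha\in R_+}k_\alpha\alpha$. The *principal range* is defined by
$$
(\rho_{|k|},\vartheta)+|k_{\rm sht}|<1. \tag{5.1}
$$
In the simply-laced case this reads $|k|<1/h$, where $h$ is the Coxeter number.

Condition (5.1) says that the simplex
$$
\mathcal C_k=\{x\mid\alpha_i(x)>\kappa_{\alpha_i},\ 0\le i\le n\}
$$
is nonempty. It is then positively homothetic to $\mathcal C$. Its vertex corresponding to a vertex $v$ of $\mathcal C$ is $v^*=v+\frac12\sum_{0<\tilde\alpha\in R_v}|k_\alpha|\,\alpha$. Define the convex $\widehat W_v$-invariant sets
$$
K_v=\mathrm{conv}(W_v\,v^*),\qquad U_v=\{x\mid\tilde\alpha(x)>\kappa_\alpha\text{ whenever }\tilde\alpha(v)>0\}.
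$$
Using $\widehat W$, we extend these definitions to the vertices $y$ of all alcoves.

**Lemma 5.1.** *Assume (5.1).*

*(i) The set $U_v$ contains $\mathcal C_k$ and $K_v$.*

*(ii) The sets $K_y$ are pairwise disjoint, and the sets $U_y$ cover $\mathbb R^n$.*

*(iii) Every weight $\xi$ of a unitary $\mathcal H_v$-module satisfies $\Re\xi\in K_v$.*

*Proof.* (i) Let $\alpha_i$ be the simple root not vanishing at $v$. If $\tilde\alpha(v)>0$, the expansion of $\tilde\alpha$ in simple roots involves $\alpha_i$. It also involves a simple root of the same length as $\tilde\alpha$. So $U_v$ contains every $x\in\overline{\mathcal C}_k$ with $\alpha_i(x)>\kappa_{\alpha_i}$, in particular $v^*$. Now use convexity and invariance.

(ii) A closed alcove that meets $U_y$ contains $y$. So it suffices to separate $K_v$ from $K_{v'}$ for two vertices of $\mathcal C$. The vector $b=v'-v$ is dominant for $R_v$ and antidominant for $R_{v'}$. Thus $(b,\cdot)$ has its maximum on $K_v$ at $v^*$, and its minimum on $K_{v'}$ at $v'^*$. Since $v'^*-v^*$ is a positive multiple of $b$, the two sets are disjoint.

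Next let $x\in\overline{\mathcal C}$, and let $x'$ be the nearest point of $\overline{\mathcal C}_k$. Let $J$ index the walls of $\mathcal C_k$ through $x'$. Then $x'-x$ is a nonnegative combination of the gradients of the $\alpha_j$, $j\in J$. Both points are dominant for $W_J=\langle s_j,\,j\in J\rangle$, so $x\in\mathrm{conv}(W_Jx')$. Choose a vertex $v$ fixed by $W_J$. The proof of (i) gives $x'\in U_v$, and hence $x\in U_v$.

(iii) The element $X_b^v$ is a product of an element of length zero and of factors $N_s^{\pm1}$, taken along a reduced decomposition of $b\in\Gamma_v$ (see [Ra]). In a unitary module these factors have norm at most $q^{-\kappa_\alpha/2}$, where $\alpha$ is the corresponding root. Counting the walls crossed gives
$$
-(b,\Re\xi-v)\le\frac12\sum_{0<\tilde\alpha\in R_v}|k_\alpha|\,|(b,\alpha)|\qquad\text{for all }b\in P.
$$
The right side is the support function of $K_v-v$. ∎

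**Induced modules.** For an irreducible $\mathcal H_v$-module $\pi$, put $\mathcal I_\pi=\mathbb H\otimes_{\mathcal H_v}\pi$. Consider the following condition on a weight $\xi$ of $\pi$:
$$
X_{\tilde\alpha}(\xi)\ne1,\,t_\alpha^{\pm1}\ \text{ for }\tilde\alpha\notin R_v,\qquad u\xi\ne\xi\ \text{ for }u\notin\widehat W_v. \tag{5.2}
$$
By Lemma 5.1, it holds for all unitary $\pi$ in the principal range.

**Lemma 5.2.** *Assume (5.2). Then $\mathcal I_\pi$ is irreducible, and $\pi\subset\mathcal I_\pi$ is a sum of generalized weight spaces. The projection $p_\pi$ along the other generalized weight spaces satisfies $p_\pi H|_\pi=\pi(E_v(H))$.*

*Proof.* Write $\mathcal I_\pi=\bigoplus_u T_u\otimes\pi$, using shortest representatives $u$ of $\widehat W/\widehat W_v$. The filtration by the length of $u$ is $X$-stable, and the piece indexed by $u$ has weights in $u\widehat W_v\xi$. These sets are disjoint by (5.2). So $\mathcal I_\pi=\bigoplus_{y\in\widehat Wv}M_y$, where $M_{uv}$ collects the weights in $u\widehat W_v\xi$, and $M_v=\pi$.

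The group $\Pi$ permutes the $M_y$, and $\Phi_i$ maps $M_y$ to $M_{s_iy}$. We have $\Phi_i^2=t_i^{-1}(1-t_iX_{\alpha_i})(1-t_iX_{\alpha_i}^{-1})$. By (5.2), $\Phi_i$ is therefore injective on $M_y$ whenever $s_iy\ne y$. Hence every nonzero submodule meets $M_v$, and so equals $\mathcal I_\pi$.

Write $E_v(H)=g^{-1}A$ as in Lemma 2.1; note that $g(\pi)\ne0$. The element $H'=gH-A$ is supported on a finite set $S\subset\widehat W\setminus\widehat W_v$. Choose a $\widehat W_v$-invariant Laurent polynomial $f$ that vanishes at $\xi$ but nowhere on $S^{-1}\widehat W_v\xi$.

The product over $u\in S$ of the commuting operators $B\mapsto u(f)B-Bf$ kills $H'$. Since $f$ acts by zero on $\pi$, the polynomial $\prod_{u\in S}u(f)$ kills $H'\pi$. This polynomial commutes with $p_\pi$ and is invertible on $\pi$. Thus $p_\pi H'|_\pi=0$. ∎

We call $\Theta_\pi(H)=\mathrm{tr}(p_\pi H|_\pi)$ the *truncated character* of $\mathcal I_\pi$.

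**Theorem 5.3 (Plancherel formula).** *Assume (5.1), and let $v$ be any vertex of $\mathcal C$.*

*(i) For irreducible unitary $\pi$, the modules $\mathcal I_\pi$ are irreducible and pairwise nonisomorphic. The number $z_v(\pi)$ is finite and nonzero. It is positive when $v=0$.*

*(ii) For all $H\in\mathbb H$ and $p\in\mathcal C_k$,*
$$
\mathrm{Tr}(H)=\int_{\Re\xi=p}H_{\rm id}\,\Omega\;d\xi=\int\Theta_\pi(H)\;z_v(\pi)\,d\eta_v(\pi). \tag{5.3}
$$

*(iii) In (5.3) one may replace $\Theta_\pi(H)$ by $\Theta_\pi(\gamma(H))$, for any $\gamma$ in the projective $PSL_2(\mathbb Z)$. For $v=0$ and $\gamma=\sigma^{-1}$, this decomposes $\mathrm{Tr}$ over the modules induced from $\mathcal H_Y=\langle T_1,\dots,T_n,Y_b\rangle$.*

*Proof.* (i) Use Lemmas 5.1 and 5.2. The module $\pi$ is recovered from $\mathcal I_\pi$ as the sum of the generalized weight spaces with $\Re\xi\in K_v$.

For $v=0$, unitarity gives $\bar\xi^{-1}\in W\xi$. The function $z_0$ has real coefficients and is invariant under $X\mapsto X^{-1}$, so $z_0(\xi)$ is real. It stays real and nonzero as $\Re\xi$ is scaled down to $0$. There it is a product of squared absolute values.

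(ii) On the torus $\Re\xi=p$ we have $|t_\alpha^{\pm1}X_{\tilde\alpha}|<1$ for all $\tilde\alpha>0$. This gives the first equality. Next we need Opdam's formula [O1] in the form
$$
\langle A\rangle_v=\mathrm{ct}(A_{\rm id}\,\Omega_v),\qquad A\in\mathcal H_v. \tag{5.4}
$$

Here is a proof in our conventions. Regard $\mathcal H_v$ as an algebra over $\Lambda$, using the generators $X_b^v$. Both sides are $\Lambda$-valued traces, the right side by the proof of Theorem 3.1(i). Both equal $1$ at $1$. For nonzero $R_v$-dominant $b$, both vanish at $X_b^v$, and also at $X_{Nb}^vA$ for large $N$. Apply the induction of Theorem 3.1(ii) to their difference. The elements $X_a^vu$ with $u\ne{\rm id}$ are treated as there, and each $X_a^v$ is conjugate modulo $\mathfrak m$ to a dominant one. This proves (5.4).

Now write $E_v(H)=g^{-1}A$ and $f=z_v/g$. Then $H_{\rm id}\Omega=fA_{\rm id}\Omega_v$. Let $f_N$ be the sum of the terms $X_{[b,j]}$ of $f$ with $[b,j](v)\le N$. These are central elements of $\mathcal H_v$. They converge to $f$ locally uniformly on $\{\Re\xi\in U_v\}$. By (5.4) and (2.3),
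$$
\int_{\Re\xi=p}f_N\,A_{\rm id}\,\Omega_v\,d\xi=\int f_N(\pi)\,\mathrm{tr}\,\pi(A)\,d\eta_v(\pi).
$$
Lemma 5.1 lets us pass to the limit on both sides. By Lemma 5.2, $f(\pi)\,\mathrm{tr}\,\pi(A)=z_v(\pi)\,\Theta_\pi(H)$.

(iii) Apply (ii) to $\gamma(H)$ and use Theorem 3.1(iii). ∎

**Comments.** (a) The maps $B\mapsto B|_\pi\in\mathcal I_\pi\otimes\pi^*$ are homomorphisms from the left regular representation. Formula (5.3) for $H=AB$ expresses the pairing $\mathrm{Tr}(AB)$ as an integral of pairings in these modules.

(b) By [O2], $\eta_v$ is a finite sum of measures over tempered residual subtori, with densities proportional to $\Omega_v^\bullet$. The densities in (5.3) are therefore proportional to the theta quotients $\Omega^\bullet$.

(c) As $q\to0$ with $t$ fixed, $z_0\to1$. So $\mathrm{Tr}$ tends to the regular AHA trace on both $\mathcal H_0$ and $\mathcal H_Y$.

## 6. Residual points and discrete series

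For a vertex $v$, complete the regular representation along $\mathcal H_v$:
$$
L_v=\mathbb H\otimes_{\mathcal H_v}L^2(\mathcal H_v).
$$
In the principal range, $z_vE_v(H)$ is a bounded operator on $L^2(\mathcal H_v)$. So $\mathrm{Tr}$ extends to $L_v$ by $H\otimes A\mapsto\langle z_vE_v(H)A\rangle_v$.

**Definition 6.1.** (i) An irreducible $\mathbb H$-module containing an $X$-eigenvector is *square integrable* if it embeds into some $L_v$.

(ii) Suppose that a module $M$ has a finite resolution by projectives $\mathbb H^{m_j}e_j$, where the $e_j$ are idempotent matrices. Its *formal degree* is
$$
d(M)=\sum_j(-1)^j\sum_i\mathrm{Tr}\,(e_j)_{ii}.
$$

The number $d(M)$ is the value of $\mathrm{Tr}$ on the Hattori–Stallings rank of $M$, so it does not depend on the resolution. By Theorem 3.1, it does not change when $M$ is twisted by the projective $PSL_2(\mathbb Z)$.

**Theorem 6.2.** *Assume that (5.1) holds or that $q$ is generic.*

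*(i) The square integrable $\mathbb H$-modules are exactly the $\mathcal I_\delta$, where $v$ runs over the vertices of $\mathcal C$ modulo $\Pi$ and $\delta$ over the discrete series of $\mathcal H_v$. They are pairwise nonisomorphic.*

*(ii) A point is $\widehat W$-conjugate to a weight of a square integrable module if and only if it is residual for $\Omega$.*

*(iii) For a weight $\xi$ of $\delta$, and the rational number $C_\delta$ from (F1),*
$$
d(\mathcal I_\delta)=z_v(\delta)\,d(\delta)=C_\delta\;\Omega^\bullet(\xi)\ne0. \tag{6.1}
$$
*In the principal range, this is the mass of $\mathcal I_\delta$ in (5.3).*

*Proof.* Let $y$ be a vertex of any alcove. In the principal range, say that $\xi$ *belongs to* $y$ if $\Re\xi\in K_y$. Outside it, say so if every $q^{-(b,y)}|X_b(\xi)|$ is a product of rational powers of the $t_\nu$.

This notion is $\widehat W$-equivariant. By Lemma 5.1 or by genericity, a point belongs to at most one vertex, and a point belonging to $v$ satisfies (5.2).

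Every weight $\xi$ of $\delta$ belongs to $v$. In the principal range this is Lemma 5.1(iii). In the generic case, note that the gradients of the binomials of $\Omega_v$ vanishing at $\xi$ span $\mathbb R^n$, since otherwise $\Omega_v$ would have infinitely many residual points. Hence each $|X_b^v(\xi)|$ is a product of rational powers of the $t_\nu$.

(i) By Lemma 5.2, $\mathcal I_\delta$ is irreducible. It embeds into $L_v$ because $\mathbb H$ is free over $\mathcal H_v$. Its weights determine the orbit $\widehat Wv$, and hence $v$ modulo $\Pi$. The generalized weight spaces belonging to $v$ then recover $\delta$.

Conversely, write $L^2(\mathcal H_v)=L_d\oplus L_c$, where $L_d$ is the finite-dimensional sum of all discrete series submodules. An $X$-eigenvector in $L_c$ would generate a finite-dimensional submodule of $L_c$, which is impossible. By the length filtration, $\mathbb H\otimes_{\mathcal H_v}L_c$ has no $X$-eigenvectors either. So a square integrable submodule of $L_v$ lies in $\mathbb H\otimes_{\mathcal H_v}L_d$, which is a direct sum of modules $\mathcal I_\delta$.

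(ii) No binomial of $z_v$ vanishes at a weight of $\delta$. So these weights are residual for $\Omega$, by (F1).

Conversely, any point $\xi$ can be moved by $\widehat W$ so that all binomials of $\Omega$ vanishing at it come from a single $R_v$. In the principal range this holds because the $U_y$ cover $\mathbb R^n$.

For generic $q$, let $\tilde\beta_j$ be the roots of the vanishing binomials. An integral relation $\sum m_j\tilde\beta_j=[0,a]$ makes $q^a$ a monomial in the $t_\nu^{\pm 1}$, so $a=0$. Hence the $\tilde\beta_j$ have a common zero. Their common zero set is an intersection of mirrors, so it contains a vertex.

If $\xi$ is residual for $\Omega$, it is then residual for $\Omega_v$, and (F1) applies.

(iii) Take a resolution of $\delta$ as in (F2), given by idempotent matrices $e_j$ over $\mathcal H_v$. Put $f_\delta=\sum_j(-1)^j\sum_i(e_j)_{ii}$. Induction is exact, so $d(\mathcal I_\delta)=\mathrm{Tr}(f_\delta)$.

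For irreducible tempered $\pi$, we have $\mathrm{tr}\,\pi(f_\delta)=EP(\delta,\pi)$. By (F2) this is $1$ if $\pi\cong\delta$ and $0$ otherwise. So (5.3) gives (6.1) in the principal range.

For fixed $t$, neither $\delta$ nor $f_\delta$ depends on $q$. Theorem 4.1 therefore extends (6.1) from small $q$ to all generic $q$. ∎

In particular, (ii) covers all the $\mu$-residual points of [CH] at which the numerator of $\mu$ does not vanish.

**The polynomial representation.** Let all $t_\nu>1$, and let $\delta_0$ be the character $N_g\mapsto t^{-l(g)/2}$ of $\mathcal H_0$. It sends $T_i$ to $t_i^{1/2}$ and $X_b$ to $q^{-(\rho_k,b)}$. It belongs to the discrete series, with $1/d(\delta_0)=\sum_gt^{-l(g)}$.

Letting $H$ act on $\mathscr X$ through $\sigma(H)$ gives the module $\mathcal I_{\delta_0}$. The functional $\mathrm{ct}(f\mu)$ is a $Y$-eigenfunctional with the same eigenvalues as $1\in\mathscr X$ [C1]. In the principal range it follows that
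$$
\Theta_{\delta_0}(\sigma^{-1}H)=\frac{\mathrm{ct}(H(1)\,\mu)}{\mathrm{ct}(\mu)},\qquad \mu=\prod_{\tilde\alpha>0}\frac{1-X_{\tilde\alpha}}{1-t_\alpha X_{\tilde\alpha}} .
$$
So the coinvariant of [CH] is an atom of the decomposition in Theorem 5.3(iii).

In the simply-laced case the product (6.1) telescopes, and Bott's formula supplies the constant. In terms of the degrees $d_i$ of $W$,
$$
d(\mathscr X)=\frac1{|\Pi|}\prod_{i=1}^n\frac{\theta(t^{-1})\,\theta(t^{1-d_i})}{(q;q)_\infty^2\;\theta(t^{-d_i})}.
$$
This has a pole at $k=-1/h$. Thus the principal range extends up to an actual singularity of $\mathrm{Tr}$.

## 7. The symmetry of formal degrees

Consider triples $(w;x,y)$, where $w\in W$ has no eigenvalue $1$, and $x,y\in\mathbb R^n$ satisfy $x-wx\in P$ and $y-wy\in P$. Two triples are *equivalent* if they differ by the simultaneous action of $W$ and by translations of $x$ and $y$ by $P$. There are finitely many classes, and $SL_2(\mathbb Z)$ permutes them by acting on $(x,y)$.

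Let $w_x\in\widehat W$ be the element with linear part $w$ that fixes $x$. Put
$$
g(w;x,y)=q^{-(y-wy,\,x)}X_{y-wy}\,w_x\in\mathbb H_1 .
$$

Every class contains a triple with $x\in\overline{\mathcal C}$. Suppose that $w_x\in W_x$ for such a triple. Then $x$ is a vertex and $g(w;x,y)$ is an elliptic element of $\Gamma_x^\circ$. In this case set
$$
\phi(w;x,y)=\sum_\delta d(\mathcal I_\delta)\;\chi_\delta\bigl(g(w;x,y)\bigr), \tag{7.1}
$$
summed over the discrete series of $\mathcal H_x$, with $\chi_\delta$ as in (F3). If $w_x\notin W_x$, set $\phi(w;x,y)=0$.

The two points play different roles here: $x$ selects an AHA, and $y$ selects a conjugacy class in its Weyl group.

**Theorem 7.1.** *Under the assumptions of Theorem 6.2, $\phi$ depends only on the class of the triple. For every $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$,*
$$
\phi(w;\,ax+by,\,cx+dy)=\phi(w;\,x,\,y).
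$$

*Proof.* We first return to formal parameters. The trace extends to the $\mathfrak m$-adic completion of $\mathbb H$, coefficientwise in $q$.

Let $g\in\mathbb H_1$ satisfy $g^N=1$, and let $\hat g$ be any lift. Then $\tilde g=\hat g\,(\hat g^N)^{-1/N}$ is a lift with $\tilde g^N=1$. Two such lifts $\tilde g,\tilde g'$ are conjugate by the unit $\frac1N\sum_{j=0}^{N-1}\tilde g'^{\,j}\tilde g^{-j}$. Thus $\psi(g)=\mathrm{Tr}(\tilde g)$ is well defined and invariant under conjugation. By Theorem 3.1(iii), it is invariant under $\tau_\pm$.

Enlarge $\mathbb H_1$ by allowing rational indices in $X$ and $Y$. Then
$$
g(w;x,y)=(Y_xX_y)\,w\,(Y_xX_y)^{-1}.
$$
So this element has finite order, and equivalent triples give elements conjugate in $\mathbb H_1$.

At $t=1$, the automorphism $\tau_+$ fixes $W$ and $X_b$ and sends $Y_b$ to $q^{-(b,b)/2}X_bY_b$. Likewise, $\tau_-$ fixes $W$ and $Y_b$ and sends $X_b$ to $q^{-(b,b)/2}X_bY_b$. Hence
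$$
\tau_+\,g(w;x,y)=g(w;x,x+y),\qquad\tau_-\,g(w;x,y)=g(w;x+y,y).
$$
So $\psi(g(w;x,y))$ has all the symmetries claimed for $\phi$. It remains to compare the two functions. Let $x\in\overline{\mathcal C}$ and $g=g(w;x,y)$.

If $w_x\notin W_x$, take $\hat g\in\mathcal H_x^\circ\varpi$ with ${\rm id}\ne\varpi\in\Pi_x$. Then $\tilde g$ lies in the closure of $\mathcal H_x^\circ\varpi$, where $\mathrm{Tr}$ vanishes. So $\psi(g)=0$.

If $w_x\in W_x$, conjugate $g$ in $\Gamma_x^\circ$ so that its fixed point lies in the closed fundamental alcove of $\Gamma_x^\circ$. Let $G$ be the finite stabilizer of that point. The $N_h$, $h\in G$, span a subalgebra that is semisimple for all $t_\nu>0$. Its primitive central idempotents $e_\chi(t)$ are real-analytic in $t$ and are labeled by the irreducible characters $\chi$ of $G$. Put
$$
c_g=\sum_\chi\frac{\chi(g)}{\chi(1)}\,e_\chi(t).
$$

The $\mathfrak m$-adic completion of this subalgebra is a product of matrix algebras, and we may take $\tilde g$ in it. Both $\tilde g$ and $c_g$ have trace $\chi(g)$ in the block $\chi$. So they differ by a sum of commutators. Therefore $\psi(g)$ is the Taylor expansion of $\mathrm{Tr}(c_g)$ at $t=1$.

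The $q$-coefficients of $\mathrm{Tr}(c_g)$ are real-analytic in $t$. So the symmetries of $\psi$ hold for these series at every $t>0$.

Now fix $t$ and take $q$ small. Ranks of idempotents are constant along the deformation in (F3), so $\mathrm{tr}\,\pi(c_g)=\chi_\pi(g)$. By (5.3),
$$
\mathrm{Tr}(c_g)=\int\chi_\pi(g)\,z_x(\pi)\,d\eta_x(\pi).
$$

Only finitely many irreducible $\pi$ have $\chi_\pi(g)\ne0$. It suffices to check this for $\mathcal H_x^\circ$. Its irreducible modules have bounded dimension, so the $\chi_\pi$ give only finitely many functions on the elliptic classes. If $\pi$ and $\pi'$ give the same nonzero function, then $EP(\pi,\pi')>0$ by (F3). They then have the same central character, and each central character carries finitely many irreducible modules.

Thus only the atoms of $\eta_x$ contribute, and $\mathrm{Tr}(c_g)=\phi(w;x,y)$ by (6.1). This proves the theorem for small $q$. By (6.1), both sides of the claimed identity are meromorphic in $q$, which gives the general case. ∎

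**Concluding remarks.** The theorem gives linear relations among the theta quotients $\Omega^\bullet(\xi)$. Their coefficients are built from Weyl group characters and the AHA constants $C_\delta$. We do not claim that these relations determine the $C_\delta$ for every root system. It would be interesting to compare them with the exotic Fourier transform of formal degrees studied in [CO].

## 8. Formulas for $B_2$

Let the short roots be $\pm\varepsilon_1,\pm\varepsilon_2$, and put $X_i=X_{\varepsilon_i}$, $t=t_{\rm sht}$, $u=t_{\rm lng}$. Let $F$ and $G$ be the functions (2.2) for short and long roots; their nomes are $q$ and $q^2$. Then
$$
\Omega=F(X_1)\,F(X_2)\,G(X_1X_2)\,G(X_1/X_2).
$$
Deleting the vanishing binomial from $F(t)$ and from $G(u)$ gives
$$
r=\frac{\theta_{\rm sht}(t)^2}{(q;q)_\infty^2\,\theta_{\rm sht}(t^2)},\qquad 
r'=\frac{\theta_{\rm lng}(u)^2}{(q^2;q^2)_\infty^2\,\theta_{\rm lng}(u^2)} .
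$$

The point $a=\varepsilon_1/2$ is a vertex of $\mathcal C$, with $R_a$ of type $A_1\times A_1$. Theorem 7.1 gives $\phi(-1;0,a)=\phi(-1;a,0)$.

Both elements $g$ lie in the Coxeter groups $Q\rtimes W_x$. The sums (7.1) may be computed for the Hecke algebras of these groups, since the discrete part of the regular trace restricts to the discrete part. Take $t<u<1$. Then all their discrete series modules are one-dimensional (see [OS2]), and the constants come from the Poincaré series.

| $x$ | $(X_1,X_2)$ | number of modules | $\chi_\delta(g)$ | $z_x(\delta)\,d(\delta)$ |
|---|---|---|---|---|
| $0$ | $(tu,\,t)$ | 1 | $1$ | $rr'F(tu)G(t^2u)$ |
| $0$ | $(t/u,\,t)$ | 1 | $1$ | $-rr'F(t/u)G(t^2/u)$ |
| $0$ | $(-u,\,-1)$ | 2 | $-1$ | $\frac14r'^2F(-1)F(-u)$ |
| $a$ | $(q/t,\,t)$ | 1 | $1$ | $r^2G(q)G(qt^2)$ |

We obtain
$$
rr'\Bigl(F(tu)G(t^2u)-F(t/u)G(t^2/u)\Bigr)-\tfrac12\,r'^2F(-1)F(-u)=r^2\,G(q)\,G(qt^2).
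$$
The three products on the left are linearly independent, already at $q=0$. So their coefficients $1,-1,-\frac12$ are determined by the right side, whose constant comes from rank one.

**The case of $A_1$.** Here $\Omega=F(X_\alpha)$ has simple poles at $X_\alpha=t^{\pm1}$ and vanishes at $X_\alpha=1$. Its partial fraction expansion gives, for $j\ne0$,
$$
\mathrm{Tr}(1)=r\Bigl(\frac{1+t}{1-t}+2\sum_{i\ge1}\frac{q^i(t^i-t^{-i})}{1-q^i}\Bigr),\qquad
\mathrm{Tr}(X_\alpha^j)=r\,\frac{q^j(t^{-j}-t^j)}{1-q^j}.
$$
By Theorem 3.1, the second expression also equals $\mathrm{Tr}(Y_\alpha^{-j})$. For $j=1$ we have $Y_\alpha^{-1}=T_1^{-1}T_0^{-1}$. With $A=t+t^{-1}-2$, the Fourier invariance then reads
$$
A\;\mathrm{ct}\left(\frac{q\,\Omega}{(1-X_\alpha)(1-qX_\alpha^{-1})}\right)=\mathrm{ct}(X_\alpha\,\Omega)=Aq+A(A+1)^2q^2+\cdots .
$$
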